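\documentclass[10pt,conference]{IEEEtran}
\usepackage{times}
\usepackage[cmex10]{amsmath}
\usepackage{amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\one}{\mathbf{1}}

\title{Rate-Compatible Codes with Zero Dispersion\\ and Quasi-Polynomial Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rate-compatible codes are constructed that deliver $k$ bits over any discrete memoryless channel of capacity $C>0$ in $k/C+o(\sqrt{k})$ channel uses on average, with vanishing error probability. The only feedback is a single acknowledgment. When the channel dispersion is positive, every fixed-length code with error probability below $1/2$ has an overhead of order at least $\sqrt{k}$. It was known that incremental redundancy removes this overhead for random codes under exhaustive decoding. The proposed codes remove it with a successive decoder that runs in time $2^{(\log k)^{O(1)}}$. The construction is a multi-level transform of the polar type in which almost every decoding stage sees the same share of the fluctuation of the noise. Extra parity bits can therefore be divided among the stages without knowing the noise. As a consequence, the truncations of one code attain the optimal second-order length at all error probabilities below $1/2$.
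\end{abstract}

\section{Introduction}

In hybrid automatic repeat request with incremental redundancy (HARQ-IR), the transmitter keeps extending a codeword until the receiver acknowledges it. This has two benefits. The rate adapts to an unknown channel, and it also adapts to the noise that actually occurred.

The first benefit is available at low complexity. Building on polar codes \cite{Arikan}, Hong, Hui and Mari\'c \cite{HHM} and Li, Tse, Chen and Shen \cite{LTCS} constructed rate-compatible codes that achieve the capacities of a sequence of degraded channels. The degradation assumption was removed in \cite{MHMHH}, and a practical design for arbitrary lengths was recently proposed in \cite{Zhang}.

The second benefit concerns the overhead beyond $k/C$. On a channel with capacity $C$ and dispersion $V>0$, the shortest fixed-length code for $k$ bits and error probability $\epsilon<1/2$ has length
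\begin{equation}\label{eq:normal}
\frac{k}{C}+\sqrt{\frac{kV}{C^3}}\,Q^{-1}(\epsilon)+O(\log k),
\end{equation}
where $Q$ is the Gaussian tail function \cite{Strassen,PPV10}. Polyanskiy, Poor and Verd\'u \cite{PPV11} showed that one acknowledgment eliminates the $\sqrt k$ term from the average length. In this sense HARQ-IR has \emph{zero dispersion}. Their proof uses a random code and a search over all $2^k$ messages. On the erasure channel the search can be replaced by Gaussian elimination, and at short lengths convolutional codes perform well in simulations \cite{WCW}. For general channels, the best overhead we know to be proved at low complexity is $k^{1/2+\alpha}$, for any fixed $\alpha>0$. It is attained by fixed-length polar codes with large kernels \cite{GRY,WD} and is larger than the overhead in \eqref{eq:normal}.

The difficulty is that a successive decoder works in stages, and the number of parity bits that each stage needs is random. The transmitter does not know which stage is short of parity, so it has to serve all of them, and the surplus of one stage is of no use to the next. With only two stages whose needs fluctuate independently, the average waste is already of order $\sqrt k$.

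In this paper we show that a successive decoder can nevertheless reach zero dispersion. On every discrete memoryless channel (DMC), our codes have average length $k/C+o(\sqrt k)$ and are decoded in quasi-polynomial time. We know of no earlier construction, even for the binary symmetric channel, with overhead $o(\sqrt k)$ and decoding time $2^{k^{o(1)}}$. The result is asymptotic. The channel is assumed known, the code is obtained by random selection, and we do not reach polynomial time.

Several ingredients come from earlier work. The recursive architecture is that of polar codes with large random kernels \cite{Arikan,GRY,WD}, with outputs grouped into larger symbols as in \cite{PSL}. Staggering blocks in time was used by Hassani and Urbanke \cite{HU} to obtain universality. Here it is applied to consecutive parts of a single source, for a different purpose. Incremental random hashing is standard in Slepian--Wolf coding \cite{Draper}, and the mapping to channel inputs is due to Gallager \cite{Gallager}. A recursion of the form \eqref{eq:rec} below is known in statistical physics \cite{DR}. The contribution of this paper is a pair of transforms that divide the fluctuation of the noise equally among the stages, together with the resulting code.

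Section~\ref{sec:prelim} contains definitions and three elementary lemmas. Section~\ref{sec:stair} introduces the staircase transform. Section~\ref{sec:main} states the main results and explains the idea, and Section~\ref{sec:con} gives the encoder and the decoder. All proofs are collected in Section~\ref{sec:proofs}, and Section~\ref{sec:end} concludes.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary. We take $k$ large and put
\[
\Lambda=\lceil\log k\rceil,\qquad \mu=\Lambda^2,\qquad g=\Lambda^{13}.
\]
We write $[t]_a^b$ for $t$ clipped to $[a,b]$, $\sd$ for standard deviation and $\|\cdot\|_p$ for the $L^p$ norm. A probability or other quantity is \emph{negligible} if it is at most $2^{-c\Lambda^2}$, where $c>0$ depends only on the channel. Each negligible event below is a union of $k^{O(1)}$ events whose probabilities are bounded directly, so $c$ does not deteriorate with the depth of a recursion. Arithmetic on real numbers is counted at unit cost.

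\subsection{Rate-Compatible Codes with Stop Feedback}

The encoder maps a uniform $k$-bit message to a sequence of channel inputs. The truncations of this sequence form a rate-compatible family in the sense of \cite{HHM}. The decoder consists of a stopping time $T$ for the channel outputs and an estimate of the message made at time $T$. Its error probability is $P_e$. Every such code satisfies \cite{PPV11}
\begin{equation}\label{eq:conv}
\E T\ge \big((1-P_e)k-1\big)/C .
\end{equation}

Let $W$ be the channel and $P$ a capacity-achieving input distribution with output distribution $PW$. The information density is $\imath(x;y)=\log\big(W(y|x)/PW(y)\big)$. For each $x$ in the support of $P$, it is bounded and has conditional mean $C$ \cite{Gallager}. We choose $P$ to minimize the average conditional variance of $\imath$. The minimum is the dispersion $V$.

\subsection{Sources and Random Hashing}

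A \emph{source} is a pair $(X,S)$, where $X$ is a random binary vector and $S$ is side information. Its self-information is $h(X|S)=-\log \Pr(X|S)$, with mean $H(X|S)$. The list of values of $\Pr(\cdot|S)$ is its \emph{table}. We often split $X$ into \emph{steps} $X_1,\dots,X_q$ and write $X_{\le j}=(X_1,\dots,X_j)$. Random matrices and other random choices of the code are added to the side information as they are introduced.

\begin{lemma}\label{lem:hash}
Let $Z=(A_jX_{\le j})_{j\le q}$, where the $A_j$ are independent uniform binary matrices with $a_j$ rows. Put $a=\sum_j a_j$ and $h_j=h(X_j|X_{<j},S)$.
\begin{enumerate}
\item[(a)] Except with probability $2(q+1)2^{-\mu}$, $h(Z|S)$ is within $\mu$ of $\min_{0\le i\le q}\{\sum_{j\le i}h_j+\sum_{j>i}a_j\}$.
\item[(b)] If $h_j\ge a_j+\mu$ for all $j$ except with probability $\epsilon$, then $H(Z|S)\ge a-2q2^{-\mu}-\epsilon(a+q)$.
\item[(c)] Given any $(X,S)$ with $h_j\le a_j-\mu$ for all $j$, the vector $X$ is the unique most likely one consistent with $Z$, except with probability $q2^{-\mu}$.
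\end{enumerate}
\end{lemma}

For a real random variable $x$ with an independent copy $x'$, let $\|x\|_*$ be the least $s\ge0$ such that $\E e^{t(x-x')}\le e^{s^2t^2}$ for all real $t$.

\begin{lemma}\label{lem:norm}
The quantity $\|\cdot\|_*$ is a seminorm that vanishes on constants. It is not increased by a $1$-Lipschitz map, and its square is subadditive over independent sums. If $|x|\le a$, then $\|x\|_*\le\sqrt2\,a$. Finally, $\Pr(|x-\E x|>t\|x\|_*)\le2e^{-t^2/4}$.
\end{lemma}

\begin{lemma}\label{lem:max}
Let $(f_i,F_i)$, $i\le M$, be i.i.d., where $f_i$ is a nondecreasing random function on a finite subset of $\mathbb R$ and $|f_i|\le F_i$. Then
\[
\E\max_t\Big|\sum_i\big(f_i(t)-\E f_i(t)\big)\Big|^2\le100\,M\,\E F_1^2 .
\]
\end{lemma}

These lemmas are proved in Section~\ref{pf:basic}.

\section{The Staircase Transform}\label{sec:stair}

The transform acts on a source with $q$ steps and $\Lambda^{O(1)}$ bits. Its parameters are a \emph{width} $w$, an \emph{offset} $\Delta$, a \emph{range} $R\ge2\mu$ and \emph{centers} $c_1,\dots,c_q$. They are integers of size $\Lambda^{O(1)}$, and $\Delta$ and $R$ are multiples of $gw$. We assume that there are random variables $D_j$ such that, off a negligible event,
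\begin{equation}\label{eq:range}
h(X_j|X_{<j},S)=c_j+D_j,\quad |D_j|\le R/2\quad(j\le q).
\end{equation}
In particular $c_j\ge-R/2$.

Append $2R$ fresh uniform \emph{filler} bits to each step. For each $j$, hash the first $j$ padded steps with a uniform matrix having $c_j+3R$ rows. The hash bits are released according to a clock $t$. By time $t$, the first
\[
a_j(t)=c_j+2R+[t-j\Delta]_{-R}^{R}
\]
bits of hash $j$ have been released. The bits that are present from the start form the \emph{head}.

Draw a shift $U$ uniformly from $\{0,w,\dots,\Delta-w\}$. For each integer $i$, the bits released during $(iw-U,(i+1)w-U]$ form a \emph{frame}. With $t_\kappa=\kappa gw$, \emph{packet} $\kappa$ consists of the $g$ frames covering $(t_\kappa-U,t_{\kappa+1}-U]$. We keep the packets with
\[
-R\le t_\kappa<(q+1)\Delta+R,
\]
which contain all hash bits outside the head. Each packet, padded with zeros to a fixed length, is a new source whose $g$ steps are its frames. Its side information consists of $S$, the matrices, $U$, the head and the earlier packets. Its table can be computed from the table of $X$ by enumeration.

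Let $\alpha(t)$ be the number of $j\le q$ with $j\Delta<t+R$. Let $\beta(t)$ be the largest $i\in\{0,\dots,q\}$ that minimizes $\sum_{j\le i}(D_j+j\Delta-t)$, and put
\[
K(t)=\alpha(t)-\beta(t).
\]
Informally, $\alpha$ counts the steps whose release has begun and $\beta$ counts those already determined.

\begin{lemma}\label{lem:stair}
The transform has the following properties.
\begin{enumerate}
\item[(a)] The length of the head plus the conditional entropies of all packets is at most $H(X|S)+2Rq$, up to a negligible amount.
\item[(b)] Off a negligible event, the padded input is the unique most likely one given the head and all packets.
\item[(c)] The function $\beta$ is nondecreasing. For any $y$, with $\omega=\max_j|D_j-y|$,
\[
\Big[\frac{t-y-\omega}{\Delta}-1\Big]_0^q\le\beta(t)\le\Big[\frac{t-y+\omega}{\Delta}\Big]_0^q .
\]
\item[(d)] Let $x$ be a centered random variable. Suppose that, off a negligible event, $x-wK(t_\kappa-U)$ is a constant and $K$ varies by at most $B$ during packet $\kappa$. Then there are constants $\gamma_j$ and centered variables $e_j$ such that, off a negligible event, frame $j$ of the packet has conditional self-information $\gamma_j+x+e_j$. Moreover,
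\begin{align*}
|e_j|&\le2Bw+4\mu,\\
\E e_j^2&\le4\mu^2+(Bw+2\mu)^2\,4qgw/\Delta .
\end{align*}
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
See Section~\ref{pf:stair}.
\end{IEEEproof}

\section{Main Results}\label{sec:main}

\begin{theorem}\label{thm:main}
For every DMC with capacity $C>0$ there are rate-compatible codes with stop feedback, one for each $k$, such that
\[
\E T\le k/C+o(\sqrt k),\qquad P_e\le k^{-\Omega(\log k)},
\]
and encoding and decoding take time $2^{(\log k)^{O(1)}}$. More precisely, let $I_n$ be the information density accumulated in the first transmission, which has a fixed length $n\sim k/C$. Then
\begin{equation}\label{eq:path}
T\le n+\frac{k-I_n}{C}+\zeta,\qquad \zeta\ge0,\quad \E\zeta=o(\sqrt k).
\end{equation}
\end{theorem}
\begin{IEEEproof}
See Section~\ref{pf:main}.
\end{IEEEproof}

By \eqref{eq:conv}, $\E T=k/C+o(\sqrt k)$. Inequality \eqref{eq:path} says that the retransmissions need only make up for the information that the first transmission failed to deliver. It also controls the distribution of $T$.

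\begin{theorem}\label{thm:disp}
If $V>0$, the same codes satisfy, for every real $a$,
\[
\limsup_{k\to\infty}\Pr\Big(T>k/C+a\sqrt{kV/C^3}\Big)\le Q(a).
\]
Hence, for every $\epsilon\in(0,1/2)$, a truncation of the code has error probability at most $\epsilon$ and length within $o(\sqrt k)$ of the optimum \eqref{eq:normal}.
\end{theorem}
\begin{IEEEproof}
See Section~\ref{pf:disp}.
\end{IEEEproof}

\subsection{Main Idea}

The receiver recovers the transmitted word from its channel outputs and from parity checks, which are supplied one after another. Ideally it would need only as many checks as the conditional self-information of the word. Let $\bar G$ be the deviation of this quantity from its mean. Suppose that every decoding stage needed its own mean plus a \emph{fixed fraction of $\bar G$}. The transmitter could then deal out checks in these fixed proportions, and all stages would be satisfied at the same moment.

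We arrange this in two parts. First, a short block is split into $J$ steps, each of which carries nearly $1/J$ of the fluctuation of the block. For this we use a hierarchy of clusters, each hashed so lightly that only an unusually quiet cluster is resolved. A level resolves a small fraction $p=Q(z)$ of the block. It takes a share $p$ of the fluctuation and adds an error of relative variance at most $2p/z^2$. The shares add linearly and the errors are orthogonal, so about $1/p$ levels take a constant share with an error of order $1/z$.

Second, the staircase transform turns a sequence of nearly equal steps into a longer sequence of nearly equal steps. Applied repeatedly to groups of independent copies, it spreads the fluctuation of the whole word over about $\sqrt k$ stages. Each of these is small enough for exhaustive search.

\subsection{Example}

Suppose that $D_j=y$ for all $j$. Away from the two ends of the staircase, $\beta(t)$ is within one of $(t-y)/\Delta$, so $K(t)$ is within one of $(R+y)/\Delta$. A frame has self-information close to $wK$. Its deviation from the mean is therefore $yw/\Delta$, up to an error of order $w$, and this is the same for all frames. If the input consists of $m$ independent copies of a source and $\Delta=w\sqrt m$, then a frame fluctuates only as much as one step of one copy.

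For comparison, take $q=1$ and a Gaussian $y$. Then the random part of $K(t)$ is the indicator of $y>t-\Delta$, which is a different function of $y$ for each frame. The standard deviations of the frames add up to $\int\sqrt{Q(t)(1-Q(t))}\,dt\approx1.61$ times that of $y$. Avoiding such a factor at every level is the purpose of the staircase.

\section{General Code Construction}\label{sec:con}

We fix a large integer $J$ and describe a random code for $k\ge k_0(J)$. Implied constants do not depend on $J$. We use the parameters
\[
w_1=\Lambda^4,\qquad w_0=\Lambda^9,\qquad \sigma=\Lambda^{10},\qquad m=\Lambda^{64}.
\]

\subsection{The Source}

Let $\nu=2\Lambda$. Fix a map $\psi$ from $\F_2^\nu$ to the support of $P$ that takes the uniform distribution to within $O(k^{-2})$ of $P$. There are $N$ independent uniform \emph{symbols} in $\F_2^\nu$. Each is independently selected with probability $\pi$, and the selected symbols are sent through $\psi$ and the channel. Their number is $n$. The side information is the selection pattern together with the channel outputs.

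An unselected symbol has self-information $\nu$, and a selected one has $\nu-\imath(x;y)+O(k^{-2})$. The self-information of all symbols is therefore
\begin{equation}\label{eq:total}
N\nu-I_n+o(1).
\end{equation}

Let $z$ be the constant provided by Lemma~\ref{lem:share} below. Put $p=Q(z)$, $b=\lceil\log\Lambda\rceil$ and
\[
s_j=\Big\lceil\frac{\ln(1-j/J)}{\ln(1-p)}\Big\rceil,\qquad 0\le j<J .
\]
Let $n_0=k/C-\Lambda\sqrt k$, and let $M=m^r$ be the largest power of $m$ with $M\Lambda^{82}\le2n_0$. Let $L$ be the least multiple of $b^{s_{J-1}-1}$ that is at least $2n_0/M$. Finally, put $N=LM$ and $\pi=n_0/N$. Then
\[
1\le r\le\Lambda,\qquad \Lambda^{82}\le L\le2\Lambda^{146},\qquad \tfrac13\le\pi\le\tfrac12 .
\]

The symbols form $M$ \emph{blocks} of length $L$. Let $G$ be the centered self-information of a block and $\sigma_0=\sd(G)$. The self-information of a symbol is within $O(1)$ of its mean, and the random selection keeps its variance bounded below. Hence $\sigma_0=\Theta(\sqrt L)$ and $\|G\|_*=O(\sigma_0)$. The sum $\bar G$ of the $M$ copies of $G$ has standard deviation $\bar\sigma=\sigma_0\sqrt M=\Theta(\sqrt k)$.

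\subsection{Splitting a Block into Equal Shares}

Divide a block into $b^{s_{J-1}-1}$ equal \emph{clusters} of level $1$. A cluster of level $s+1$ is a union of $b$ clusters of level $s$, so the block itself has level $s_{J-1}$. Let $B_1$ be the self-information of a cluster of level $1$, and define recursively
\begin{equation}\label{eq:rec}
\begin{aligned}
\ell_s&=\lfloor\E B_s-z\sd(B_s)\rfloor,\\
B_s^+&=\max(B_s-\ell_s,0),\qquad B_{s+1}=\textstyle\sum B_s^+,
\end{aligned}
\end{equation}
where the sum runs over the $b$ subclusters.

The symbols of each cluster of level $s$ are hashed with an independent uniform matrix having $\ell_s$ rows. For $j<J$, step $X_j$ consists of all hashes of levels $s_{j-1}+1,\dots,s_j$. Step $X_J$ is the block itself.

\begin{lemma}\label{lem:share}
For every $J\ge2$ there is $z$ such that, for large $k$, there are integers $c_j$ and random variables $D_j$ with
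\[
\big\|\max_j|D_j-G/J|\big\|_6\le\sigma_0J^{-8/5}.
\]
Off a negligible event, $h(X_j|X_{<j},S)=c_j+D_j$ and $|D_j|\le\Lambda^{3/2}\sigma_0$ for all $j$.
\end{lemma}
\begin{IEEEproof}
See Section~\ref{pf:share}.
\end{IEEEproof}

Let $\Delta_0$ be $\sigma_0J^{-8/5}$ rounded up to a multiple of $gw_0$. Then $\Delta_0\sim\sigma_0J^{-8/5}$ and $\Delta_0\ge\Lambda^{40}$. We apply the staircase transform to each block, with $q=J$, the centers of Lemma~\ref{lem:share}, width $w_0$, offset $\Delta_0$ and range $\Lambda^2\Delta_0$. Condition \eqref{eq:range} holds by the lemma. We call the resulting packets \emph{initial}. Each initial packet is a source with $M$ independent copies, one per block.

\subsection{Refinement}

\begin{definition}
A source with $g$ steps and $\Lambda^{O(1)}$ bits is \emph{flat with level $x$} if there are constants $\gamma_j$ and centered random variables $x,e_1,\dots,e_g$ such that
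\[
\|x\|_*\le\sigma,\qquad |e_j|\le\sigma,\qquad \E e_j^2\le5\Lambda^4,
\]
and, off a negligible event, $h(X_j|X_{<j},S)=\gamma_j+x+e_j$ for all $j$.
\end{definition}

Given $M$ independent copies of a flat source, divide them into groups of $m$. Merge the $j$th steps within a group into one step, and apply the staircase transform with $q=g$, centers $\lfloor m\gamma_j\rfloor$, width $w_1$, offset $\Delta_1=w_1\sqrt m$ and range $R_1=4\Lambda\sigma\sqrt m$. Each group uses fresh randomness. We will see that every resulting packet is again flat. It has $M/m$ independent copies, and we treat it in the same way.

After $r$ rounds we reach \emph{final} packets, each with a single copy. A packet is \emph{inner} if $R_1\le t_\kappa<g\Delta_1-R_1$. A final packet is \emph{regular} if it arose from inner packets in all $r$ rounds.

For a real parameter $v$, the \emph{syndrome} $\mathsf s(v)$ consists of all heads and of a uniform random hash of each final packet. With $\gamma=\sum_j\gamma_j$ for that packet, the number of rows used is
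\begin{equation}\label{eq:rows}
\begin{cases}
\lceil\gamma+v/\sqrt M+9\Lambda^2gw_1\rceil&\text{if it is regular},\\
\lceil\gamma+2\Lambda\sigma g\rceil&\text{otherwise},
\end{cases}
\end{equation}
or zero if this is negative. Increasing $v$ only appends rows.

\begin{proposition}\label{prop:ref}
Let $(X,S)$ be flat with $\|x\|_*\le\sigma/2$, and let $x_1,\dots,x_M$ be the levels of its copies. Off a negligible event, the following holds for every $v\ge g\sum_ix_i$. Algorithm~\ref{alg} recovers all copies and all filler bits from $\mathsf s(v)$, and
\[
|\mathsf s(v)|\le MH(X|S)+F'+\eta v+O(\Lambda^6g\sqrt M).
\]
Here $F'$ is the number of filler bits used and $\eta=(1-8\Lambda^{-6})^r$.
\end{proposition}
\begin{IEEEproof}
See Section~\ref{pf:ref}.
\end{IEEEproof}

We apply this construction to every initial packet. Their flatness is checked in Section~\ref{pf:main}.

\subsection{Order of the Parity Checks}

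Let $\lambda=J^{3/5}$ and $\chi=J^{11/20}$. Initial packet $\kappa$ lies in \emph{window} $d=\lfloor t_\kappa/\Delta_0\rfloor$. Put $\delta_d=\min(|d|,|d-J|)$ and
\begin{align*}
f_d&=\one\{0\le d<J\}+\one\{1\le d+\Lambda^2\le J\}\\
&\quad+\lambda\min(1,\lambda^2/\delta_d^2).
\end{align*}
The packet is assigned a share and a margin,
\[
\rho_\kappa=\frac{gw_0}{J\Delta_0}\one\{0\le d<J\},\qquad \phi_\kappa=gw_0\sqrt M\,f_d^{2/3}.
\]
The shares sum to one. For a real parameter $u\le k^2$, we use the syndrome of packet $\kappa$ with parameter
\begin{equation}\label{eq:alloc}
v_\kappa(u)=\rho_\kappa u+\chi\phi_\kappa\big(1+\max(u,0)/\bar\sigma\big).
\end{equation}

Let $\mathbf x$ be the vector of all $N\nu$ symbol bits and all $F$ filler bits. Every head bit and every syndrome bit is a linear function of $\mathbf x$. We list these parity checks as follows. First come $\mu$ independent uniform \emph{verification} checks. Next come the heads of the blocks and the syndrome bits that are present for every $u$. The remaining syndrome bits follow in the order in which they appear as $u$ increases. The list has length $k^{O(1)}$.

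\subsection{Encoding}

The first $N\nu+F-k$ checks have a kernel of dimension at least $k$. Fix a linear injection of the messages into this kernel, and add a uniform vector known to both sides. The result is $\mathbf x$. It is uniform and independent of all the matrices, and the receiver knows the values of these first checks.

The first transmission consists of the $n$ selected symbols. The values of the remaining checks are then sent in order with a short code of length $\Lambda^7$, rate at least $C-\Lambda^{-2}$ and negligible maximal error probability. Such a code exists because the random coding exponent is quadratic near capacity \cite{Gallager}. It is decoded by exhaustive search.

\subsection{Sequential Decoding}

After each short codeword, provided that all heads are available, the receiver runs Algorithm~\ref{alg} on the $M$ blocks. In the outermost call each group is a single block. In all other calls a group has $m$ copies. If the resulting estimate of $\mathbf x$ passes the verification checks, the receiver acknowledges and outputs the corresponding message. It stops in any case at the end of the list.

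\begin{algorithm}[h]
\caption{Successive decoding}\label{alg}
\begin{algorithmic}[1]
\Procedure{Decode}{tables of the copies of a source}
\If{the source is a final packet}
\State \textbf{return} the most likely value that agrees with the available rows of its hash
\EndIf
\For{each packet $\kappa$, in increasing order}
\State in each group, compute the table of packet $\kappa$ given the head and the earlier packets
\State recover all copies of packet $\kappa$ by \textsc{Decode}
\EndFor
\State \textbf{return} in each group the most likely padded input
\EndProcedure
\end{algorithmic}
\end{algorithm}

Each enumeration involves $O(\Lambda^{147})$ bits, and there are $k^{O(1)}$ enumerations over all attempts. This gives the running time in Theorem~\ref{thm:main}.

\section{Proofs}\label{sec:proofs}

\subsection{Proofs of Lemmas \ref{lem:hash}--\ref{lem:max}}\label{pf:basic}

\emph{Lemma~\ref{lem:hash}.} Fix $(X,S)$. The vectors that first differ from $X$ at step $i+1$ have total probability at most $2^{-\sum_{j\le i}h_j}$. Each is consistent with $Z$ with probability $2^{-\sum_{j>i}a_j}$. Averaging over the matrices gives
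\begin{equation}\label{eq:first}
\E\,2^{-h(Z|S)}\le\sum_{i=0}^q2^{-\sum_{j\le i}h_j-\sum_{j>i}a_j},
\end{equation}
where the term $i=q$ accounts for $X$ itself.

Markov's inequality gives the lower bound in (a). For the upper bound, $h(Z|S)$ is at most $\sum_{j\le i}h_j$ plus the self-information of the last $q-i$ hashes given $(X_{\le i},S)$. The self-information of a vector exceeds its length by more than $\mu$ with probability at most $2^{-\mu}$. A union bound over $i$ completes (a).

For (b), multiply \eqref{eq:first} by $2^a$ and apply Jensen's inequality. The conditional mean of $a-h(Z|S)$ is at most $\log(1+q2^{-\mu})$ when the hypothesis holds, and at most $a+q$ in any case.

For (c), the terms $i<q$ bound the expected probability of all other consistent vectors by $q2^{-\mu}\Pr(X|S)$. Apply Markov's inequality.

\emph{Lemma~\ref{lem:norm}.} The triangle inequality follows from H\"older's inequality, and independent sums factor. By symmetry, $\E e^{t(x-x')}=\E\cosh(t|x-x'|)$. This gives the claims on Lipschitz maps and bounded variables. Jensen's inequality and the Chernoff bound give the tail estimate.

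\emph{Lemma~\ref{lem:max}.} By symmetrization, it suffices to bound the $L^2$ norm of $\max_t|\sum_i\varepsilon_if_i(t)|$ by $5(M\E F_1^2)^{1/2}$, where the $\varepsilon_i$ are random signs. Given $(f_i,F_i)$, write $f_i(t)=-F_i+2F_i\Pr(\theta_i\le t)$ for a random threshold $\theta_i\in\mathbb R\cup\{\infty\}$. Given also the thresholds, the sums $\sum_i\varepsilon_iF_i\one\{\theta_i\le t\}$ are partial sums in a fixed order. By Doob's inequality their maximum has norm at most $2(\sum_iF_i^2)^{1/2}$. The claim follows from Jensen's inequality and the triangle inequality. \hfill$\blacksquare$

\subsection{Proof of Lemma \ref{lem:stair}}\label{pf:stair}

When \eqref{eq:range} holds, padded step $j$ has conditional self-information $c_j+2R+D_j$. This exceeds the $c_j+R$ rows of the head by at least $\mu$. By Lemma~\ref{lem:hash}(b), the entropy of the head is its length up to a negligible amount. The head and the packets are functions of the padded input, so the chain rule gives (a). The full hash has $c_j+3R$ rows, so (b) follows from Lemma~\ref{lem:hash}(c).

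The largest minimizer of $\sum_{j\le i}(D_j+j\Delta)-it$ is nondecreasing in $t$. The term $D_j+j\Delta-t$ is nonpositive if $j\Delta\le t-y-\omega$ and positive if $j\Delta>t-y+\omega$. This proves (c).

For (d), condition on $U$ and apply Lemma~\ref{lem:hash}(a) at every frame boundary. Off a negligible event, the bits released by such a time $t$ have self-information within $\mu$ of
\[
\Phi(t)=\sum_ja_j(t)+\min_i\sum_{j\le i}\big(D_j-[t-j\Delta]_{-R}^R\big).
\]
With or without clipping, the terms with $t-j\Delta\ge R$ are negative and those with $t-j\Delta\le-R$ are positive. The other terms are not clipped. Hence $\beta(t)$ attains this minimum, and at all but finitely many $t$,
\[
\Phi'(t)=\#\{j>\beta(t):|t-j\Delta|<R\}=K(t).
\]
So the conditional self-information of a frame is within $2\mu$ of the integral of $K$ over the frame.

Off the negligible events, let $e'_j$ be the self-information of frame $j$ minus $wK(t_\kappa-U)$. On them, let $e'_j=0$. Then $|e'_j|\le Bw+2\mu$, and $|e'_j|\le2\mu$ unless $K$ jumps during the packet. The function $K$ has at most $2q$ jumps and does not depend on $U$. Each jump falls in the closed interval of the packet for at most $g+1$ of the $\Delta/w$ values of $U$. A jump therefore has probability at most $4qgw/\Delta$. Taking $e_j=e'_j-\E e'_j$ proves (d). \hfill$\blacksquare$

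\subsection{Proof of Lemma \ref{lem:share}}\label{pf:share}

Fix $z>0$ for now. The numbers $\ell_s$ are nonnegative. This is clear for $s=1$, and for larger $s$ it follows from $\E B_{s+1}\ge bz\sd(B_s)$ and $\sd(B_{s+1})\le\sqrt b\,\sd(B_s)$.

By Lemma~\ref{lem:hash}(a) with $q=1$, hashing a cluster with $\ell_s$ rows changes its conditional self-information from $h$ to $\max(h-\ell_s,0)$, up to an error $\mu$, off a negligible event. Disjoint clusters are independent, and a block contains at most $\Lambda$ clusters in all. Hence the self-information of the block, given all hashes of level at most $s$, is within $\Lambda^3$ of the sum of $B_s^+$ over its clusters of level $s$. Let $\Gamma_s$ be this sum after centering, and let $\Gamma_0=G$. Put
\[
\tilde D_j=\Gamma_{s_{j-1}}-\Gamma_{s_j}\quad(j<J),\qquad \tilde D_J=\Gamma_{s_{J-1}} .
\]
By the chain rule there are integers $c_j$ such that, off a negligible event, $h(X_j|X_{<j},S)-c_j$ is within $3\Lambda^3$ of $\tilde D_j$. We define $D_j$ as the former quantity off this event and as $\tilde D_j$ on it.

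Since $\Lambda^3=o(\sigma_0)$, it suffices to study $\tilde D_j$. By Lemma~\ref{lem:norm}, $\|\Gamma_s\|_*=O(\sigma_0)$ uniformly in $s$ and $z$. This gives the tail bound in the lemma, and it also gives $\|\tilde D_j-G/J\|_{12}=O(\sigma_0)$.

Let $G'$ be the centered self-information of a cluster of level $s$, and define
\[
\epsilon_s=\limsup_{k\to\infty}\frac{\Var\big(B_s^+-(1-p)^sG'\big)}{\Var G'},\qquad\epsilon_0=0.
\]
We claim that $\epsilon_s\le\epsilon_{s-1}+2p/z^2$.

The pair $(G',B_s)$ is a sum of i.i.d.\ pairs whose number tends to infinity. After centering and normalizing, these pairs have bounded moments of every order. So along any subsequence on which the covariance matrix converges, $(G',B_s-\E B_s)/\sd(G')$ tends to a Gaussian pair, with all moments. Write the limit as $(\hat G,\tau Y)$, where $Y$ is standard normal. Then $0<\tau\le1$. Indeed $\tau=1$ for $s=1$, and each level multiplies $\tau^2$ by $\Var\max(Y+z,0)\in(0,1]$. Also, $\Var(\tau Y-(1-p)^{s-1}\hat G)\le\epsilon_{s-1}$.

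The normalized $B_s^+$ tends to $\tau\max(Y+z,0)$. The covariance of $\max(Y+z,0)$ with $Y$ is $1-p$, so
\[
\max(Y+z,0)=\text{const}+(1-p)Y+\mathcal N,
\]
where $\mathcal N$ is a centered function of $Y$ that is uncorrelated with $Y$. Since $(\hat G,Y)$ is Gaussian, $\mathcal N$ is also uncorrelated with $\hat G$. It is the residual of the best affine approximation, so comparison with $Y+z$ gives
\[
\E\mathcal N^2\le\E\big[(Y+z)^2\one\{Y<-z\}\big]\le2p/z^2 .
\]
The last inequality holds because the overshoot of $-Y$ beyond $z$ is stochastically smaller than an exponential variable of rate $z$. Orthogonality now proves the claim.

Summing over independent clusters does not change the ratio that defines $\epsilon_s$. Moreover, $ps_j\le1+\ln J$ and $|(1-p)^{s_j}-(1-j/J)|\le p$. Therefore
\[
\limsup_{k\to\infty}\frac{\|\Gamma_{s_j}-(1-j/J)G\|_2}{\sigma_0}\le p+\frac{\sqrt{2+2\ln J}}{z}.
\]
The right side tends to zero as $z\to\infty$. So $\|\tilde D_j-G/J\|_2/\sigma_0$ can be made as small as we wish for all $j$. The inequality $\|\cdot\|_6\le\|\cdot\|_2^{1/5}\|\cdot\|_{12}^{4/5}$ and a sum over $j$ complete the proof. \hfill$\blacksquare$

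\subsection{Proof of Proposition \ref{prop:ref}}\label{pf:ref}

\emph{One round.} Consider a group of $m$ copies with levels $x_i$ and errors $e_{i,j}$. Put
\[
y=\sum_ix_i,\qquad D_j=y+\sum_ie_{i,j}+m\gamma_j-\lfloor m\gamma_j\rfloor .
\]
Lemma~\ref{lem:norm} gives $|y|\le R_1/4$ off a negligible event. The sum $\sum_ie_{i,j}$ has variance at most $5m\Lambda^4$, its terms are bounded by $\sigma$, and $\Delta_1=\Lambda^4\sqrt m$. By Bernstein's inequality, $\max_j|D_j-y|\le\Delta_1$ off a negligible event. Thus \eqref{eq:range} holds.

When these two bounds hold, Lemma~\ref{lem:stair}(c) gives
\begin{equation}\label{eq:K}
K(t-U)=\Big[\frac{t+R_1}{\Delta_1}\Big]_0^g-\Big[\frac{t-y}{\Delta_1}\Big]_0^g+\theta(t),
\end{equation}
with $|\theta(t)|\le5$. When they fail, set $\theta(t)=0$. A packet lasts less than $\Delta_1$, so by \eqref{eq:K} the function $K$ varies by at most $11$ during it.

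We define the level $x'$ of packet $\kappa$ as the centered version of
\[
\begin{cases}
y/\sqrt m+w_1\theta(t_\kappa)&\text{if it is inner},\\
-w_1\big[(t_\kappa-y)/\Delta_1\big]_0^g+w_1\theta(t_\kappa)&\text{otherwise}.
\end{cases}
\]
For an inner packet, the second term of \eqref{eq:K} is not clipped when $|y|\le R_1/4$. So Lemma~\ref{lem:stair}(d) applies in both cases, with $B=11$. The new errors satisfy
\[
|e_j|\le23w_1,\qquad \E e_j^2\le4\Lambda^4+O(w_1^2g^2/\sqrt m)\le5\Lambda^4 .
\]
By Lemma~\ref{lem:norm}, $\|x'\|_*\le\|x\|_*+8w_1$. Since $8rw_1\le\sigma/2$, the packets of all $r$ rounds are flat.

\emph{Final packets.} By induction on the rounds, a regular final packet has level $M^{-1/2}\sum_{i\le M}x_i+x''$, where $x''$ is centered and $\|x''\|_*\le8rw_1$. Off a negligible event, its self-information is at most
\[
\gamma+gM^{-1/2}\sum_ix_i+8\Lambda^2gw_1+23gw_1 .
\]
For any other final packet the corresponding bound is $\gamma+\Lambda\sigma g+23gw_1$.

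If $v\ge g\sum_ix_i$, the number of rows in \eqref{eq:rows} exceeds these bounds by at least $\mu+1$. Apply Lemma~\ref{lem:hash}(c) to the first $\lceil h\rceil+\mu$ rows, where $h$ is the self-information of the packet. Off a negligible event, the packet is decoded correctly for all such $v$, provided that its side information is correct. Lemma~\ref{lem:stair}(b) gives the same for the last line of Algorithm~\ref{alg}. Induction on the order of the decisions shows that all of them are correct.

\emph{Length.} Summing Lemma~\ref{lem:stair}(a) over all transforms shows that the lengths of the heads and the entropies of the final packets add up to at most $MH(X|S)+F'+1$.

For a final packet, $\gamma$ exceeds the entropy by at most one. Indeed, the self-information is nonnegative and equals $\gamma+gx+\sum_je_j$ off a negligible event. The latter variable has mean $\gamma$ and second moment $\Lambda^{O(1)}$, so the claim follows from the Cauchy--Schwarz inequality.

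A round produces $\sqrt m\,(1-8\Lambda^{-6})$ inner packets and at most $\sqrt m\,(1+9\Lambda^{-6})$ packets in all. Hence there are $\eta\sqrt M$ regular final packets and $O(\Lambda^{-5}\sqrt M)$ others. All numbers in \eqref{eq:rows} are positive in the case under consideration, and summing them gives the stated length. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{thm:main}}\label{pf:main}

\emph{Step 1: the initial packets are flat.} Let the level of initial packet $\kappa$ be $w_0K(t_\kappa-U)$ after centering. Since $|K|\le J$, its seminorm is at most $\sqrt2Jw_0\le\sigma/2$. Lemma~\ref{lem:stair}(d) with $B=2J$ gives $|e_j|\le\sigma$ and
\[
\E e_j^2\le4\Lambda^4+O(J^3gw_0^3/\Delta_0)\le5\Lambda^4 .
\]
So Proposition~\ref{prop:ref} applies. Write $x_{\kappa,i}$ for the level in block $i$, and define $Z_\kappa$ by
\begin{equation}\label{eq:Z}
g\sum_{i\le M}x_{\kappa,i}=\rho_\kappa\bar G+gw_0Z_\kappa .
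\end{equation}

\emph{Step 2: the needs are nearly proportional to $\bar G$.} For one block put
\[
\bar y=\frac{G}{J\Delta_0},\quad \bar\omega=\max_j\frac{|D_j-G/J|}{\Delta_0},\quad \Xi=|\bar y|+\bar\omega+2 .
\]
Then $\|\bar\omega\|_6\le1$ by Lemma~\ref{lem:share}, and $\|\Xi\|_6=O(\lambda)$. For packets in window $d$, the variable $Z_\kappa$ is the centered sum over the blocks of
\[
\alpha(t_\kappa-U)-\big(\beta(t_\kappa-U)+\bar y\,\one\{0\le d<J\}\big).
\]
Both terms are nondecreasing in $\kappa$.

The first term is deterministic unless $1\le d+\Lambda^2\le J$, and in that case it is within one of a constant. For the second, Lemma~\ref{lem:stair}(c) gives
\[
[d-2-\bar y-\bar\omega]_0^J\le\beta(t_\kappa-U)\le[d+1-\bar y+\bar\omega]_0^J .
\]
So the second term differs from the constant $[d]_0^J$ by at most
\[
(2+\bar\omega)\one\{0\le d<J\}+\max(\Xi-\delta_d,0).
\]
The last summand has second moment at most $\min(\E\Xi^2,\E\Xi^6/\delta_d^4)$. Applying Lemma~\ref{lem:max} to the two terms, after subtracting the constants, yields
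\[
\E\max_{\kappa\text{ in window }d}Z_\kappa^2=O(Mf_d^2).
\]

We have $\sum_df_d^{2/3}=O(J+\lambda^{5/3})=O(J)$. Put $\xi=\max_\kappa gw_0|Z_\kappa|/\phi_\kappa$. Bounding the maximum over the windows by a sum, we obtain
\begin{equation}\label{eq:xi}
\E\xi^2=O\Big(\sum_df_d^{2/3}\Big)=O(J).
\end{equation}
Each window contains $\Delta_0/(gw_0)$ packets, so also
\begin{equation}\label{eq:phi}
\sum_\kappa\phi_\kappa=O(J\Delta_0\sqrt M)=O(J^{-3/5}\bar\sigma).
\end{equation}

\emph{Step 3: the number of checks needed.} Define
\[
u^*=\begin{cases}\bar G&\text{if }\xi\le\chi,\\ |\bar G|+\bar\sigma\xi/\chi&\text{otherwise}.\end{cases}
\]
Since $|\bar G|=O(k)$ and $\xi\le\sqrt M\Lambda^{O(1)}$ always, $u^*\le k^2$. By \eqref{eq:alloc} and \eqref{eq:Z}, for every $\kappa$,
\[
v_\kappa(u^*)\ge\rho_\kappa\bar G+\xi\phi_\kappa\ge g\sum_ix_{\kappa,i}.
\]
By Proposition~\ref{prop:ref} and Lemma~\ref{lem:stair}(b), off a negligible event the decoder finds $\mathbf x$ once it has the checks for parameter $u^*$. By \eqref{eq:xi} and the Cauchy--Schwarz and Markov inequalities,
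\begin{align*}
\E(u^*-\bar G)&\le\E\big[(2|\bar G|+\bar\sigma\xi/\chi)\one\{\xi>\chi\}\big]\\
&\le2\bar\sigma\|\xi\|_2/\chi+\bar\sigma\,\E\xi^2/\chi^2=O(J^{-1/20}\bar\sigma).
\end{align*}
In particular $\E|u^*|=O(\bar\sigma)$.

We now count these checks. There are $O(\Lambda^2\Delta_0/(gw_0))$ initial packets, so the error terms of Proposition~\ref{prop:ref} add up to $O(\Delta_0\sqrt M/\Lambda)=o(\bar\sigma)$. By \eqref{eq:alloc} and \eqref{eq:phi},
\[
\eta\sum_\kappa v_\kappa(u^*)\le u^*+(1-\eta)|u^*|+O(J^{-1/20})(\bar\sigma+|u^*|),
\]
where $1-\eta=O(\Lambda^{-5})$. Lemma~\ref{lem:stair}(a) accounts for the heads of the blocks. The mean self-information of the symbols plus $\bar G$ is the quantity \eqref{eq:total}. Hence, off a negligible event, the number of checks needed is at most
\[
N\nu+F-I_n+\zeta_0,\qquad \zeta_0\ge0,\quad\E\zeta_0=O(J^{-1/20}\sqrt k).
\]

\emph{Step 4: the stopping time.} The receiver knows the first $N\nu+F-k$ checks, so at most $k-I_n+\zeta_0$ have to be sent. Over the ensemble, $I_n$ is a sum of $N$ bounded i.i.d.\ terms with total mean $k-C\Lambda\sqrt k+o(1)$. Thus $0\le k-I_n=O(\Lambda\sqrt k)$ off a negligible event. All short codewords are also decoded correctly off a negligible event. Therefore
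\[
T\le n+\frac{k-I_n+\zeta_0}{C-\Lambda^{-2}}+\Lambda^7
\]
off a negligible event, and $T\le k^{O(1)}$ always. It follows that $\zeta=\max\big(T-n-(k-I_n)/C,\,0\big)$ has mean $O(J^{-1/20}\sqrt k)$.

Given correct values of the other checks, the estimate of $\mathbf x$ at each attempt is independent of the verification matrix. A wrong estimate therefore passes with probability $2^{-\mu}$. There are $k^{O(1)}$ attempts, so $P_e$ is negligible.

\emph{Step 5: fixing the code.} Off a negligible event, $|n-n_0|\le\Lambda\sqrt k$ and the first transmission has composition within $k^{-1/4}$ of $P$. By Markov's inequality we can fix the selection pattern, the matrices, the shifts and the added vector so that
\begin{itemize}
\item $\E\zeta=O(J^{-1/20}\sqrt k)$ and $P_e$ is negligible;
\item $|n-n_0|\le\Lambda\sqrt k$;
\item all but a negligible fraction of the messages have composition within $k^{-1/4}$ of $P$.
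\end{itemize}
Every transmitted symbol of the first transmission lies in the support of $P$, so $\E I_n=nC$. Hence $\E T\le k/C+\E\zeta$.

The implied constants do not depend on $J$. Letting $J$ tend to infinity slowly enough with $k$ proves the theorem. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{thm:disp}}\label{pf:disp}

Given a message, $I_n$ is a sum of $n$ independent bounded terms with total mean $nC$. By Step 5 its variance is $(1+o(1))nV$ for all but a negligible fraction of the messages. So $(nC-I_n)/\sqrt{nV}$ tends in distribution to a standard normal variable.

By \eqref{eq:path}, $T\le k/C+(nC-I_n)/C+\zeta$. Here $n\sim k/C$ and $\zeta/\sqrt k\to0$ in probability, which gives the first claim.

The truncation at length $n'$ has error probability at most $P_e+\Pr(T>n')$. Letting $a$ decrease to $Q^{-1}(\epsilon)$ slowly with $k$ gives the second claim. \hfill$\blacksquare$

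\section{Conclusion}\label{sec:end}

Incremental redundancy removes the dispersion penalty of fixed-length coding, and we have shown that it can do so with a successive decoder of quasi-polynomial complexity, on every DMC. The construction gives almost all decoding stages the same share of the fluctuation of the noise, so that a single acknowledgment serves them all. The truncations of the same code are second-order optimal as fixed-length codes.

Three questions remain open. The first is whether the decoding time can be made polynomial. The second is how far below $\sqrt k$ the overhead can be pushed: our $o(\sqrt k)$ term improves very slowly, whereas random codes reach $O(\log k)$ at polynomially small error probability. The third is whether zero dispersion can be combined with adaptation to an unknown channel, as in \cite{HHM,LTCS}, at comparable complexity.

\begin{thebibliography}{99}

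\bibitem{Arikan} E.~Ar{\i}kan, ``Channel polarization: A method for constructing capacity-achieving codes for symmetric binary-input memoryless channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, no.~7, 2009.

\bibitem{HHM} S.-N. Hong, D.~Hui, and I.~Mari\'c, ``Capacity-achieving rate-compatible polar codes,'' arXiv:1510.01776, 2015.

\bibitem{LTCS} B.~Li, D.~Tse, K.~Chen, and H.~Shen, ``Capacity-achieving rateless polar codes,'' arXiv:1508.03112, 2015.

\bibitem{MHMHH} M.~Mondelli, S.~H. Hassani, I.~Mari\'c, D.~Hui, and S.-N. Hong, ``Capacity-achieving rate-compatible polar codes for general channels,'' arXiv:1611.01199, 2016.

\bibitem{Zhang} H.~Zhang, X.~Wang, J.~Tong, J.~Wang, and W.~Tong, ``Beyond $1\to N$ decoding: Capacity-aware rateless polar codes for IR-HARQ,'' arXiv:2605.30885, 2026.

\bibitem{Strassen} V.~Strassen, ``Asymptotische Absch\"atzungen in Shannons Informationstheorie,'' in \emph{Trans. Third Prague Conf. Inf. Theory}, 1962.

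\bibitem{PPV10} Y.~Polyanskiy, H.~V. Poor, and S.~Verd\'u, ``Channel coding rate in the finite blocklength regime,'' \emph{IEEE Trans. Inf. Theory}, vol.~56, no.~5, 2010.

\bibitem{PPV11} Y.~Polyanskiy, H.~V. Poor, and S.~Verd\'u, ``Feedback in the non-asymptotic regime,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, no.~8, 2011.

\bibitem{WCW} A.~R. Williamson, T.-Y. Chen, and R.~D. Wesel, ``Variable-length convolutional coding for short blocklengths with decision feedback,'' \emph{IEEE Trans. Commun.}, vol.~63, no.~7, 2015.

\bibitem{GRY} V.~Guruswami, A.~Riazanov, and M.~Ye, ``Ar{\i}kan meets Shannon: Polar codes with near-optimal convergence to channel capacity,'' arXiv:1911.03858, 2019.

\bibitem{WD} H.-P. Wang and I.~M. Duursma, ``Polar codes' simplicity, random codes' durability,'' \emph{IEEE Trans. Inf. Theory}, vol.~67, no.~3, 2021.

\bibitem{PSL} N.~Presman, O.~Shapira, and S.~Litsyn, ``Mixed-kernels constructions of polar codes,'' \emph{IEEE J. Sel. Areas Commun.}, vol.~34, no.~2, 2016.

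\bibitem{HU} S.~H. Hassani and R.~Urbanke, ``Universal polar codes,'' arXiv:1307.7223, 2013.

\bibitem{Draper} S.~C. Draper, ``Universal incremental Slepian--Wolf coding,'' in \emph{Proc. Allerton Conf.}, 2004.

\bibitem{Gallager} R.~G. Gallager, \emph{Information Theory and Reliable Communication}. Wiley, 1968.

\bibitem{DR} B.~Derrida and M.~Retaux, ``The depinning transition in presence of disorder: A toy model,'' \emph{J. Stat. Phys.}, vol.~156, 2014.

\end{thebibliography}

\end{document}
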